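\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem*{mthm}{Main Theorem}

\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
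\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fS}{\mathfrak{S}}

\begin{document}

\title{A height-free bound for Serre's homothety constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\parindent0em
\parskip0.7em
\maketitle

\begin{abstract}
Let $A$ be an abelian variety of dimension $g$ over a number field of degree $d$. By a theorem of Serre there is an integer $c\ge 1$ such that, for every prime $\ell$, the $\ell$-adic Galois image of $A$ contains the $c$-th powers of all homotheties. We prove that one can take $c\le q^{\kappa}$, where $\kappa$ depends only on $g$ and $d$, and $q$ is the second smallest prime above which $A$ has potentially good reduction. In particular $c$ is bounded unconditionally by a polynomial in the Faltings height. For abelian varieties with potentially good reduction everywhere it is bounded in terms of $g$ and $d$ alone.
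\end{abstract}

\section*{Introduction}

Let $A$ be an abelian variety of dimension $g\ge 1$ over a number field $K$ of degree $d$, and let $\rho_\ell$ be the representation of $\Gal(K)$ on the Tate module $T_\ell(A)$. As in \cite{GM}, {\em Serre's constant} $c(A)$ is the least integer $c\ge 1$ such that $\rho_\ell(\Gal(K))$ contains the group of homotheties $(\Zz_\ell^\times)^c$ for every prime $\ell$. The work of Bogomolov \cite{Bog}, Serre \cite{Se}, Wintenberger \cite{Wi} and Zywina \cite{Zy} gives the following information (cf.\ also \cite[Section 2]{GM}).

{\em
\begin{itemize}
\item[(H1)] The constant $c(A)$ exists. Moreover, the adelic image contains $(\widehat{\Zz}^\times)^c$ for some $c\ge1$.
\item[(H2)] For $\ell$ large and unramified in $K$, an exponent depending only on $g$ suffices. Here ``large'' can be expressed by a polynomial in $d$, the Faltings height $h_F(A)$, and the norm of an auxiliary prime whose Frobenius torus has maximal rank. Under the generalized Riemann hypothesis the auxiliary prime can be eliminated.
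\end{itemize}}

These results do not bound $c(A)$, because (H2) says nothing about the remaining primes. The problem of estimating $c(A)$ was raised by Galateau and Mart\'inez \cite{GM} in connection with the Manin--Mumford problem. For small $\ell$ their method needs a bound for the index of the Galois image in the derived group of the $\ell$-adic monodromy group, which they describe as out of reach. Estimates for $c(A)$ are known for abelian varieties with complex multiplication and for powers of elliptic curves (cf.\ \cite{Eck}, \cite[Section 5]{GM}). Lombardo and Tronto \cite{LT} obtained a uniform bound for elliptic curves over $\Qq$. This leaves the following question.

{\em Can $c(A)$ be bounded unconditionally, for arbitrary $A$, in terms of $g$, $d$ and $h_F(A)$? Is the height needed at all?}

We show that such a bound exists, and that two primes of potentially good reduction can take the place of the height. Let $N(A)$ be the product of the rational primes that lie below a place where $A$ does not have potentially good reduction. Let $q(A)$ be the second smallest prime not dividing $N(A)$.

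\begin{mthm} (cf.\ Corollaries \ref{maincoro} and \ref{heightcoro})
For all $g,d\ge 1$ there is a constant $\kappa=\kappa(g,d)$ with the following property. For every abelian variety $A$ of dimension $g$ over a number field $K$ of degree $d$ there is a positive integer $c\le q(A)^\kappa$ such that
\begin{enumerate}
\item[(a)] $\rho_\ell(\Gal(K))$ contains $(\Zz_\ell^\times)^c$ for every prime $\ell$;
\item[(b)] the adelic image of $\Gal(K)$ contains $x^c$ for every $x\in\widehat{\Zz}^\times$ with $x\equiv 1 \bmod N(A)$.
\end{enumerate}
In particular, after enlarging $\kappa$,
$$c(A)\le (\log 16N(A))^{\kappa}\qquad\mbox{and}\qquad c(A)\le \max(2,h_F(A))^{\kappa}.$$
\end{mthm}

If $A$ has potentially good reduction everywhere, then $q(A)=3$, so both exponents in (H1) are bounded in terms of $g$ and $d$. We also obtain height-free lower bounds for the degrees of torsion points and a height-free local-global principle for divisibility (cf.\ Corollary \ref{applcoro}). We do not compute $\kappa$, and we do not remove the dependence on $q(A)$. Removing it would prove the uniform boundedness conjecture for torsion points (cf.\ Remark \ref{limits}).

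The proof does not show that the Galois image is large, and it uses neither isogeny estimates nor semisimplicity. It has three parts.

(1) We place a controlled multiple of a weight operator $\Theta$ in the $\Zz_\ell$-Lie lattice of the image of inertia, after extension of scalars. For a fixed $\ell$ this is a quantitative form of Sen's argument \cite{Sen}. For large $\ell$ we use the tame inertia weights, as Serre and Wintenberger do modulo $\ell$, and we show by means of Kisin modules that they also control wild inertia (cf.\ Proposition \ref{large}). The idea of reading a Lie algebra of wild inertia off a Frobenius matrix comes from Abrashkin's nilpotent Artin--Schreier theory \cite{Ab}.

(2) We compare $\Theta$ with a single Frobenius element on the abelian quotients of the exterior powers of $T_\ell(A)$. This follows the determinant argument of Faltings \cite{Fa}.

(3) A universal identity over $\Zz$ (cf.\ Proposition \ref{universal}) turns this comparison into a scalar in the Lie lattice. The homotheties of finite order come from the theorem of Larsen and Pink \cite{LP}.

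\begin{center}{\bf Notation}\end{center}
We write $\Gal(K)$ for the absolute Galois group of a field $K$ and $\chi$ for the $\ell$-adic cyclotomic character. Let $C$ be the completion of $\ol{\Qq}_\ell$, with valuation $v$ normalized by $v(\ell)=1$ and ring of integers $\OO$. Let $W=W(\ol{\Ff}_\ell)\subset\OO$. Unlabelled tensor products are over $\Zz_\ell$. A {\em Lie lattice} in $\Mat_n(\Zz_\ell)$ is a $\Zz_\ell$-submodule, of any rank, that is closed under the bracket. On exterior powers, group elements act multiplicatively and Lie algebra elements act as derivations. Euler's function is denoted by $\phi$.

Given $A/K$, we use the closed normal subgroups
$$H_\ell=\bigcap_{p\neq \ell}\ker(\rho_p)\ \subset\ H_\ell'=\bigcap_{p>\ell}\ker(\rho_p)$$
of $\Gal(K)$.

\section{Preliminaries on linear groups}

In this section $n\ge 2$ and $b\ge 1$ are fixed integers. Our main aim is a criterion for a Lie lattice to contain a given scalar.

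\begin{defi}\label{defQ}
Let $R$ be a commutative ring, $\Gamma$ a subgroup of $\GL_n(R)$, $\Theta\in\Mat_n(R)$ and $z\in R$. Let $M(\Theta,\Gamma)$ be the smallest submodule of $\Mat_n(R)$ that contains $\Theta$ and is stable under $\ad\Theta$ and $\Ad\Gamma$. For integers $1\le r\le n$ and $0\le s\le rb$, let $Q_{r,s}(\Theta,z,\Gamma)$ be the largest quotient of $\bigwedge^rR^n$ on which $\Gamma$ acts through an abelian group and $\Theta$ acts as the scalar $sz$. We call the pair $(r,s)$ {\em unbalanced} if $2s\neq rb$.
\end{defi}

\begin{lemm}\label{field}
Let $V$ be a finite-dimensional $\ol{\Qq}$-vector space, $\Gamma$ a subgroup of $\GL(V)$, and $\Theta\in\End(V)$ diagonalizable with integer eigenvalues. View $V$ as a module over the algebra generated by $\Gamma$ and $\Theta$. If $\tr(\Theta|S)=\frac b2\dim S$ for every composition factor $S$ of $V$, then $\Id\in M(\Theta,\Gamma)$.
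\end{lemm}

{\em Proof.} The operator $\Theta$ is the derivative of a cocharacter $\mu$. The space $M=M(\Theta,\Gamma)$ is stable under $\ad(\gamma\Theta\gamma^{-1})$ for all $\gamma\in\Gamma$, so it is the Lie algebra generated by the conjugates of $\Theta$. It is generated by Lie algebras of tori, hence it is algebraic (cf.\ \cite[7.7]{Bor}). In particular it contains the semisimple parts of its elements.

Let $G$ be the Zariski closure of the group generated by $\Gamma$ and the image of $\mu$. It stabilizes $M$. The factors $S$ of a composition series of $V$ are simple $G$-modules, so $G$ acts on their direct sum through a reductive group. The image of $M$ in $\bigoplus_S\End(S)$ therefore contains the projection of $\Theta$ to the $G$-invariants. By Schur's lemma this projection acts on $S$ as $\tr(\Theta|S)/\dim S=b/2$. Thus $M$ contains an element $Y$ with $Y-\Id$ nilpotent, and the semisimple part of $Y$ is $\Id$. \hfill$\Box$

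\begin{prop}\label{universal}
There is an integer $a=a(n,b)\ge 1$ with the following property. Let $\ell$ be a prime, $\Gamma$ a subgroup of $\GL_n(\Zz_\ell)$, $z\in\OO$ and $\Theta\in\Mat_n(\OO)$ with $\prod_{i=0}^b(\Theta-iz)=0$. If $x\in\OO$ annihilates the $\OO$-module $Q_{r,s}(\Theta,z,\Gamma)$ for all unbalanced $(r,s)$, then
$$a(zx)^a\,\Id\in M(\Theta,\Gamma).$$
\end{prop}

{\em Proof.} By Nakayama's lemma, the $\Zz_\ell$-span of $\Gamma$ in $\bigoplus_r\End(\bigwedge^r\Zz_\ell^n)$ is spanned by $4^n$ elements $\gamma_j$ of $\Gamma$. We may replace $\Gamma$ by the group they generate, since this does not change the $Q_{r,s}$ and does not enlarge $M(\Theta,\Gamma)$.

Let $\cR$ be the finitely generated $\Zz$-algebra that represents tuples $(z,\Theta,\gamma_1,\dots,\gamma_{4^n})$ with $\gamma_j\in\GL_n$ and $\prod_i(\Theta-iz)=0$. Let $\mathcal M$ and $\mathcal Q_{r,s}$ be the modules attached to the universal tuple. The formation of $\mathcal Q_{r,s}$ commutes with base change. Indeed, it is the quotient of $\bigwedge^r\cR^n$ by the images of the operators $w(\Theta-sz)$ and $w(\gamma_i\gamma_j-\gamma_j\gamma_i)$, where $w$ runs over the words in $\Theta$ and the $\gamma_j^{\pm1}$. Let $I$ be the product of the zeroth Fitting ideals of the $\mathcal Q_{r,s}$ with $(r,s)$ unbalanced. Let $J$ be the annihilator of the class of $\Id$ in $\Mat_n(\cR)/\mathcal M$.

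{\bf Claim:} {\em A maximal ideal $\fm$ of $\cR'=\cR\otimes_\Zz\ol{\Qq}$ that does not contain $zI$ does not contain $J$.}

Put $V_j=(\cR'/\fm^j)^n$. The element $z$ is invertible modulo $\fm^j$. The $\ol{\Qq}$-linear operator $\Theta/z$ on $V_j$ is killed by $\prod_i(X-i)$, so it is diagonalizable with eigenvalues in $\{0,\dots,b\}$. Let $S$ be a quotient module of $V_1$ of dimension $r\ge1$, and let $s=\tr(\Theta/z\,|S)$. Then $\bigwedge^rS$ is a non-zero quotient of the fibre of $\mathcal Q_{r,s}$ at $\fm$. As $I\not\subset\fm$, this forces $2s=rb$. Since traces are additive, $V_1$ satisfies the hypothesis of Lemma \ref{field}. So does $V_j$, because its $\fm$-adic graded pieces are sums of copies of $V_1$. Hence $\Id\in\mathcal M\cR'+\fm^j\Mat_n(\cR')$ for all $j$. By Krull's intersection theorem $\Id$ lies in the localization of $\mathcal M\cR'$ at $\fm$. This proves the claim.

By the Nullstellensatz, $a_1(zI)^{a_1}\subset J$ for some integer $a_1\ge1$. We now specialize along the map $\cR\to\OO$ defined by the given tuple. Each $Q_{r,s}$ is generated by at most $2^n$ elements, so for unbalanced $(r,s)$ its Fitting ideal contains $x^{2^n}$. Thus $I\OO$ contains a power of $x$ whose exponent depends only on $n$ and $b$, and the assertion follows. \hfill$\Box$

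The next lemma plays the same role for finite groups.

\begin{lemm}\label{finite}
There is an integer $J(n)\ge1$ with the following property. Let $G$ be a finite subgroup of $\GL_n(\ol{\Ff}_\ell)$ that acts semisimply, $H$ a normal subgroup of $G$, and $h\in H$. Then there is an element $y\in H$, central in $G$, such that $\psi(y)=\psi(h)^{J(n)}$ for every homomorphism $\psi:G\to\ol{\Ff}_\ell^\times$.
\end{lemm}

{\em Proof.} By \cite[Thm.\ 0.2]{LP}, $G$ has normal subgroups $G_3\subset G_2\subset G_1$ with the following properties: $[G:G_1]$ is bounded in terms of $n$, $G_1/G_2$ is a product of finite simple groups of Lie type, $G_2/G_3$ is abelian of order prime to $\ell$, and $G_3$ is an $\ell$-group. Semisimplicity gives $G_3=1$. The group $G$ permutes the at most $n$ eigenspaces of $G_2$. Hence the centralizer $G_0$ of $G_2$ in $G_1$ is normal in $G$, and its index $i$ in $G$ is bounded in terms of $n$.

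The group $(H\cap G_0)/(H\cap G_2)$ is normal in $G_1/G_2$, so it is perfect. Thus $h^i\in[G,G]\,y_0$ for some $y_0\in H\cap G_2$. The element $y_1=\prod_{t\in G/G_0}ty_0t^{-1}$ lies in $H$, is central in $G$, and satisfies $\psi(y_1)=\psi(h)^{i^2}$. We take for $J(n)$ a common multiple of the possible values of $i^2$. \hfill$\Box$

Finally we record the form of the Lazard correspondence that we need.

\begin{lemm}\label{lazard}
Let $\ell>2n^2$. Fix a filtration of $\Ff_\ell^n$. Let $\fa\subset\Mat_n(\Zz_\ell)$ consist of the matrices whose reduction preserves the filtration and vanishes on its graded pieces. Let $R$ be a flat, $\ell$-adically complete $\Zz_\ell$-algebra.
\begin{enumerate}
\item[(a)] The maps $\exp$ and $\log$ are inverse bijections between $\fa\otimes R$ and $1+\fa\otimes R$. The logarithm of a closed subgroup of $1+\fa$ is a Lie lattice.
\item[(b)] Let $\fh\subset\fa$ be a Lie lattice and $\fh^*=\ell\fh+[\fh,\fh]$. Brackets of $n^2+1$ elements of $\fh$ lie in $\ell\fh$. No proper Lie sublattice of $\fh$ surjects onto $\fh/\fh^*$.
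\item[(c)] The set $\exp(\fh\otimes R)$ is a group, and $\log$ induces a homomorphism from it to $(\fh/\fh^*)\otimes R$.
\end{enumerate}
\end{lemm}

{\em Proof.} The first assertion follows from $\fa^2\subset\fa$ and $\fa^n\subset\ell\Mat_n(\Zz_\ell)\subset\fa$. Hence $1+\fa$ is a torsion-free analytic pro-$\ell$ group of dimension less than $\ell$. Closed subgroups of such a group correspond to Lie sublattices by \cite[Thm.\ B]{GK}.

The lower central series of $\fh$ tends to zero. So $\fh/\ell\fh$ is a nilpotent Lie algebra of dimension at most $n^2$, which gives (b).

The term of degree $j$ in the Hausdorff series has $\ell$-adic denominator at most $\ell^{\lfloor (j-1)/(\ell-1)\rfloor}$ (cf.\ \cite[II, \S8]{Bou}). Brackets of $j$ elements of $\fh$ lie in $\ell^{\lfloor(j-1)/n^2\rfloor}\fh$. Thus the terms of degree $j\ge2$ lie in $\fh^*\otimes R$ and tend to zero, which gives (c). \hfill$\Box$

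\section{The images of the inertia groups}\label{localSec}

In this section $A$ is an abelian variety of dimension $g$ over $\Qq$. We put
$$n=2g,\qquad b=|\GL_n(\Zz/12)|,\qquad K_0=\Qq(A[12]).$$
For a prime $\ell$ we write $T=T_\ell(A)$, $\rho=\rho_\ell$ and $\Gamma=\rho(\Gal(\Qq))$. By the Weil pairing, $\chi$ factors through $\Gamma$ and $\det\rho=\chi^g$. The degree $[K_0:\Qq]$ divides $b$, and $A$ is semistable over $K_0$. Thus an inertia group of $K_0$ above a prime $p$ acts unipotently on $T_{p'}(A)$ for all $p'\ne p$, hence through a pro-$p'$ group (cf.\ \cite[IX, 3.5, 4.7]{SGA}). In particular the wild inertia groups of $K_0$ above $\ell$ lie in $H_\ell$.

We begin with the large primes.

\begin{prop}\label{large}
Let $\ell>20n^2b$, and let $L$ be the Lie lattice $\log\big(\rho(H_\ell)\cap(1+\ell\End(T))\big)$. There are an operator $\Theta\in\End(T\otimes W)$ and an element $\sigma_0$ of an inertia group of $K_0$ above $\ell$, of pro-order prime to $\ell$, with the following properties.
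\begin{enumerate}
\item[(a)] $\Theta$ is diagonalizable with eigenvalues in $\{0,\dots,b\}$, and $\tr\Theta=bg$.
\item[(b)] The module $L\otimes W$ contains $\ell\Theta$ and is stable under $\ad\Theta$.
\item[(c)] The group generated by $\chi(\sigma_0)$ contains the group $\mu_{\ell-1}^b$ of $b$-th powers in $\mu_{\ell-1}$. If $\zeta\in\mu_{\ell-1}$ is an eigenvalue of $\sigma_0$ on $\bigwedge^r(T\otimes W)$, then $\Theta$ acts on the corresponding eigenspace as an integer $s\in[0,rb]$ with $\zeta^b=\chi(\sigma_0)^s$.
\end{enumerate}
\end{prop}

{\em Proof.} The ramification index $e$ of $\ell$ in $K_0$ divides $b$, so it is prime to $\ell$. An inertia group of $K_0$ above $\ell$ is therefore the absolute Galois group of $W[1/\ell](\pi)$, where $\pi^e=\ell$. Let $G$ be the subgroup that fixes a compatible system of $\ell$-power roots of $\pi$. The field of norms identifies $G$ with $\Gal(k((u)))$, where $k=\ol{\Ff}_\ell$. Let $P$ be the wild inertia subgroup of $G$. Let $\sigma_0$ topologically generate a complement of $P$, and put $\delta=\rho(\sigma_0)$. The order of $\delta$ is finite and prime to $\ell$.

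Put $\fS=W[[u]]$ and $E=u^e-\ell$. Let $\cE$ be the $\ell$-adic completion of $\fS[1/u]$ and $R$ the completed strict henselization of $\cE$. The ring $R$ carries an action of $G$ with $R^G=\cE$, and a Frobenius lift $\varphi$ with $\varphi(u)=u^\ell$. The representation $T[1/\ell]$ of the inertia group is semistable with Hodge--Tate weights $0$ and $1$ (cf.\ \cite{CI}). By Kisin's theorem \cite[\S1.3, \S2.1]{Ki}, the $G$-module $T$ is isomorphic to $\mathrm{Hom}_{\fS,\varphi}(\mathfrak M,R)$ for a free $\varphi$-module $\mathfrak M$ over $\fS$ of rank $n$ and $E$-height at most $1$. Given a basis of $T$, this means that there is $Y\in\GL_n(R)$ with
\begin{equation}\label{frame}
\sigma(Y)=Y\rho(\sigma)\ \ (\sigma\in G),\qquad B:=\varphi(Y)Y^{-1}\in\Mat_n(\fS),\qquad EB^{-1}\in\Mat_n(\fS).
\end{equation}
We call such a matrix $Y$ a {\em frame}. The group $\GL_n(\fS)$ acts on frames by left multiplication.

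{\em Step 1: The tame weights.} Choose compatible powers $u^\alpha\in R$ for $\alpha\in\Zz_{(\ell)}$, and put $\theta(\alpha)=\sigma_0(u^\alpha)/u^\alpha$. Then $\varphi(u^\alpha)=u^{\ell\alpha}$. The map $\theta$ identifies $\Zz_{(\ell)}/\Zz$ with the group of roots of unity of $W$, and $\chi(\sigma_0)=\theta(e/(\ell-1))$. Define $\nu\in\End(T\otimes W)$ and $u^\nu\in\GL_n(R)$ as follows: for $0\le\alpha<1$, they act on the $\theta(\alpha)$-eigenspace of $\delta$ as $\alpha$ and $u^\alpha$. Since $\delta$ has entries in $\Zz_\ell$, the map $\varphi$ permutes these eigenspaces. We put
$$\lambda=\ell\varphi(\nu)-\nu,\qquad\mbox{so that}\qquad \varphi(u^\nu)=u^\lambda u^\nu,\quad \sigma_0(u^\nu)=u^\nu\delta .$$
The operator $\lambda$ acts on each eigenspace of $\delta$ as an integer.

Fix a composition series of the $G$-module $T/\ell T$, and let $\fa$ be the associated lattice from Lemma \ref{lazard}. Then $\rho(P)\subset1+\fa$. Choose the basis of $T$ so that $G$ acts modulo $\ell$ by block upper triangular matrices and $\delta$ is block diagonal. The flag spanned by the initial blocks of columns of $Y\bmod\ell$ is $G$-stable, hence defined over $k((u))$. The group $\GL_n(k[[u]])$ is transitive on such flags, so we may assume that $Y\bmod\ell$ is block upper triangular. Let $Y_0$ and $B_0$ be the block diagonal parts of $Y\bmod \ell$ and $B\bmod\ell$.

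Write $v_u$ for the minimum of the $u$-adic valuations of the entries of a matrix. We have $\varphi(Y_0)=B_0Y_0$, $v_u(B_0)\ge0$ and $v_u(B_0^{-1})\ge -e$. Hence $v_u(Y_0)\ge0$ and $v_u(Y_0^{-1})\ge-e/(\ell-1)$. The matrix $h=Y_0u^{-\nu}$ is $G$-invariant, and both $v_u(h)$ and $v_u(h^{-1})$ exceed $-1$. Thus $h\in\GL_n(k[[u]])$. After changing the frame we have $Y_0=u^\nu$ and $B_0=u^\lambda$. Consequently
\begin{equation}\label{start}
Y\in\exp(\fa\otimes R)\,u^\nu,
\end{equation}
the eigenvalues of $\nu$ lie in $[0,e/(\ell-1)]$, and those of $\lambda$ lie in $[0,e]$.

Put $\Theta=(b/e)\lambda$. The equality $\det\delta=\chi(\sigma_0)^g$ gives $\tr\nu\equiv ge/(\ell-1)\bmod\Zz$. Both sides lie in $[0,1)$, so they are equal, and $\tr\lambda=(\ell-1)\tr\nu=ge$. This proves (a).

The eigenvalues of $\nu$ on $\bigwedge^r(T\otimes W)$ also lie in $[0,1)$. So $\nu$ acts as $\alpha$ on the $\theta(\alpha)$-eigenspace of $\delta$ in this module. If $\theta(\alpha)\in\mu_{\ell-1}$, then $\varphi$ preserves this eigenspace, and $\Theta$ acts on it as $s=(b/e)(\ell-1)\alpha$. Then $\chi(\sigma_0)^s=\theta(\alpha)^b$. As $\chi(\sigma_0)$ generates $\mu_{\ell-1}^e$, this proves (c).

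The eigenvalues of $\ad\nu$ lie in $(-\frac12,\frac12)$. Hence $\ad\nu$, $\ad\varphi(\nu)$ and $\ad\lambda$ are scalar on each eigenspace of $\Ad\delta$. It follows that, for every $\delta$-stable submodule $\fh$ of $\End(T)$, the module $\fh\otimes W$ is stable under $\ad\lambda$, and $\fh\otimes R$ is stable under conjugation by $u^{\pm\nu}$ and $u^{\pm\lambda}$. This gives the second half of (b).

It remains to show that $\ell\lambda\in L\otimes W$. We call a $\delta$-stable Lie lattice $\fh\subset\fa$ {\em admissible} if there is a frame of the form $Y=\exp(X)u^\nu$ with $X\in\fh\otimes R$. By (\ref{start}), $\fa$ is admissible. In Steps 2--4 we fix an admissible $\fh$ and such a frame.

{\em Step 2: We have $\ell\lambda\in\fh\otimes W$.} By Lemma \ref{lazard},
\begin{equation}\label{defS}
u^{-\lambda}B=u^{-\lambda}\exp(\varphi X)\,u^\lambda\exp(-X)=\exp(S)
\end{equation}
with $S\in\fh\otimes R$. The left side is $G$-invariant, so $S\in\fh\otimes\cE$. Let $\partial=u\,d/du$ and $\Omega=B^{-1}\partial B$. The formula for the derivative of the exponential gives
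\begin{equation}\label{dlog}
\Omega-\lambda=\sum_{i\ge0}\frac{(-\ad S)^i}{(i+1)!}\,\big(\partial S+[\lambda,S]\big).
\end{equation}
The operator $(\ad S)^{n^2}$ on $\fh\otimes\cE$ is divisible by $\ell$. Hence $\Omega-\lambda\in\fh\otimes\cE$. On the other hand $E\Omega\in u\Mat_n(\fS)$ by (\ref{frame}). The coefficient of $u^0$ in $E(\Omega-\lambda)$ is therefore $\ell\lambda$, and it lies in $\fh\otimes W$.

{\em Step 3: With $\beta=5n^2b$, the image of $S$ in $(\fh/\ell\fh)\otimes k((u))$ has a pole of order at most $2\beta$.} Let $\cB\subset\cE$ be the ring of sums $\sum_{j\ge0}(\ell u^{-e})^jx_j$ with $x_j\in\fS$. It contains $u^e/E$. Modulo $\ell^j$, its elements have poles of order at most $e(j-1)$.

Comparing coefficients shows that $(\fh\otimes\cE)\cap\Mat_n(\fS)=\fh\otimes\fS$. Thus $E(\Omega-\lambda)\in\fh\otimes\fS$, and so $\Omega-\lambda\in\fh\otimes u^{-e}\cB$. Let $\Psi=\exp(-\ad S)$, which is conjugation by $B^{-1}u^\lambda$. By (\ref{frame}) and the same remark, $u^eE\Psi$ preserves $\fh\otimes\fS$. So the matrix of $\Psi$ in a basis of $\fh$ has entries in $u^{-2e}\cB$. Inverting (\ref{dlog}) gives
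$$\partial S+[\lambda,S]=\sum_{i\ge0}\frac{(1-\Psi)^i}{i+1}\,(\Omega-\lambda).$$
The operator $(1-\Psi)^{n^2}$ on $\fh\otimes\cE$ is divisible by $\ell$, and $v(i+1)\le\lfloor i/2n^2\rfloor$. Hence the $i$-th term lies in $\ell^{\lfloor i/2n^2\rfloor}\fh\otimes\cE$. Its product with $(u^eE)^iE$ involves no negative powers of $u$, so the term also lies in $\fh\otimes u^{-e(2i+1)}\cB$. Modulo $\ell^j\fh$ only the terms with $i<2n^2j$ contribute. Therefore the sum has, modulo $\ell^j\fh$, a pole of order at most $\beta j$.

Write $S=\sum_{m,t}S_{m,t}u^{-m}$, where $S_{m,t}\in\fh\otimes W$ satisfies $[\lambda,S_{m,t}]=tS_{m,t}$ and $|t|\le e$. We have shown that
$$(t-m)S_{m,t}\in\ell^j\fh\otimes W\qquad\mbox{whenever } m>\beta j.$$
Let $m>2\beta$ and take $j=1+v(m-t)$. Then $m>\beta j$. This is clear for $j\le2$, and for $j\ge 3$ it follows from $m\ge\ell^{j-1}-e$ and $\ell>4\beta$. Hence $S_{m,t}\in\ell\fh\otimes W$, as asserted.

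{\em Step 4: Let $L_0=\log\rho(P)$. Every $\delta$-stable submodule $\fh'$ with $L_0+\fh^*\subset\fh'\subset\fh$ is admissible.} Let $V=\fh/\fh'$, and let $x$ be the image of $X$ in $V\otimes R$. The element $\sigma_0$ fixes $\exp(X)=Yu^{-\nu}$. For $\sigma\in P$ we have
$$\sigma(\exp X)=\exp(X)\cdot u^\nu\rho(\sigma)u^{-\nu}\in\exp(X)\exp(\fh'\otimes R).$$
So $x$ is $G$-invariant, that is, $x\in V\otimes k((u))$. By (\ref{defS}), the image of $S$ in $V\otimes k((u))$ is $\Ad(u^{-\lambda})\varphi(x)-x$. Suppose that $x$ has a pole of order $m\ge1$. Then this image has a pole of order at least $\ell m-e>2\beta$, contrary to Step 3. Hence $x$ lifts to some $X_0\in\fh\otimes\fS$. The frame $\exp(-X_0)Y$ lies in $\exp(\fh'\otimes R)u^\nu$.

{\em Step 5: Conclusion.} For $j\ge1$, the Lie lattice $L_j=L_0+\ell^j\fa$ is $\delta$-stable and has finite index in $\fa$. Start with $\fh=\fa$ and replace $\fh$ repeatedly by $L_j+\fh^*$. By Lemma \ref{lazard}(b) this process reaches $L_j$. So $L_j$ is admissible by Step 4, and $\ell\lambda\in L_j\otimes W$ by Step 2. Letting $j$ grow, we get $\ell\lambda\in L_0\otimes W$. By flatness $\ell\lambda\in(L_0\cap\ell\End(T))\otimes W$. This module lies in $L\otimes W$ because $P\subset H_\ell$. \hfill$\Box$

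For the remaining primes we use the Sen operator. We recall Tate's estimates (cf.\ \cite[\S3]{Ta}, \cite[\S\S3.1, 4.1]{BC}, \cite[\S14.1]{BrC}). There is an integer $w=w(\ell)\ge1$ such that the following hold for every finite extension $K$ of $W[1/\ell]$, with $H=\Gal(K(\mu_{\ell^\infty}))$.
\begin{itemize}
\item[(T1)] For every open normal subgroup $H_1$ of $H$ there is $\alpha\in C^{H_1}$ with $v(\alpha)\ge-w$ and $\sum_{\tau\in H/H_1}\tau(\alpha)=1$.
\item[(T2)] There is a finite layer $K'$ of $K(\mu_{\ell^\infty})/K$ such that $\Gal(K(\mu_{\ell^\infty})/K')$ has a topological generator $\gamma$, and there is a $\gamma$-stable decomposition $C^H=K'\oplus C'$ such that $1-\gamma$ is bijective on $C'$. The two projections, and the inverse of $1-\gamma$ on $C'$, lower valuations by at most $w$.
\end{itemize}

\begin{lemm}\label{sen}
For every finite extension $K$ of $W[1/\ell]$ there is an integer $m(K)\ge 0$ with the following property. If $L\subset\Mat_n(\Zz_\ell)$ is a Lie lattice and $\varrho:\Gal(K)\to\exp(\ell^{7w}L)$ is a continuous homomorphism, then the Sen operator of $\varrho$ lies in $\ell^{-m(K)}L\otimes\OO$.
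\end{lemm}

{\em Proof.} We carry out Sen's descent \cite{Sen} inside the groups $\exp(\Lambda_j)$, where $\Lambda_j=\ell^jL\otimes\OO$ and $j\ge2$. For $X\in\Lambda_i$ and $X'\in\Lambda_j$ with $i,j\ge2$, the Hausdorff series gives
$$\log(\exp X\exp X')\equiv X+X'\bmod\Lambda_{i+j-1}.$$
Twisting a cocycle $(c_\sigma)$ by $Y$ means replacing it by $(Y^{-1}c_\sigma\sigma(Y))$. We start with the cocycle $\varrho$.

Suppose that $c_\sigma\in\exp(\Lambda_j)$ for all $\sigma\in H$, where $j\ge7w$. Modulo $\Lambda_{j+w+1}$, the map $\sigma\mapsto\log c_\sigma$ is an additive cocycle, and it factors through a finite quotient $H/H_1$. Take $\alpha$ as in (T1), and put $X=\sum_\tau\tau(\alpha)\log c_\tau\in\Lambda_{j-w}$, summed over representatives of $H/H_1$. Then $\log c_\sigma\equiv X-\sigma X\bmod\Lambda_{j+1}$. So twisting by $\exp X$ replaces $j$ by $j+1$. In the limit we obtain a cocycle of $\Gal(K)$ that is trivial on $H$. Its values lie in $\exp(\Lambda_{6w})^H$.

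By (T2) we can now write $\log c_\gamma=X+X'$. Here $X\in\Lambda_{5w}$ has coefficients in $K'$, and $X'\in\Lambda_j$ has coefficients in $C'$, with $j\ge5w$. Let $Z=(1-\gamma)^{-1}X'\in\Lambda_{j-w}$. After twisting by $\exp Z$ we have $\log c_\gamma\equiv X\bmod\Lambda_{j+w+1}$. This gives a decomposition of the same kind with $j+1$ in place of $j$.

In the limit we find $Y\in\exp(\Lambda_{4w})$ such that the twist of $\varrho$ by $Y$ is trivial on $H$, and $\log c_\gamma\in\Lambda_{5w}$ has coefficients in $K'$. By definition the Sen operator is $Y(\log c_\gamma)Y^{-1}/\log\chi(\gamma)$. Conjugation by $Y$ preserves $L\otimes\OO$, so we can take $m(K)=v(\log\chi(\gamma))$. \hfill$\Box$

\begin{prop}\label{small}
For every prime $\ell$ there is an integer $m_\ell\ge0$, depending only on $\ell$ and $g$, with the following property. There are a $\Gamma$-stable Lie lattice $L\subset\ell^2\End(T)$ with $\exp(L)\subset\rho(H_\ell)$, and an operator $\Theta\in\End(T\otimes C)$, such that
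$$\Theta^2=b\Theta,\qquad\tr\Theta=bg,\qquad\ell^{m_\ell}\Theta\in L\otimes\OO.$$
\end{prop}

{\em Proof.} Here ``bounded'' means bounded in terms of $\ell$ and $g$. The group $U_0=\rho(H_\ell)\cap(1+\ell^2\End(T))$ is a torsion-free pro-$\ell$ group of rank at most $n^2$, and it is normal in $\Gamma$. It has a powerful characteristic subgroup $U$ of bounded index (cf.\ \cite[Thm.\ 3.10]{DDMS}). The group $U$ is uniform. Hence $L=\log U$ is a $\Gamma$-stable Lie lattice, and $U_1=\exp(\ell^{7w}L)$ has bounded index in $U$ (cf.\ \cite[Ch.\ 4]{DDMS}).

Let $I$ be the inertia subgroup of $\Gal(\Qq_\ell)$ and $I_0$ the subgroup that fixes $A[12\ell^2]$. The group $\rho(I_0)$ is pro-$\ell$. So it is the image of the wild inertia subgroup of $I_0$, and it lies in $U_0$. Thus $I_1=I\cap\rho^{-1}(U_1)$ has bounded index in $I$, and it is normal in $\Gal(\Qq_\ell)$. Together with a Frobenius element it generates an open subgroup of $\Gal(\Qq_\ell)$ of index $[I:I_1]$, whose inertia group is $I_1$.

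The field $\Qq_\ell$ has finitely many extensions of a given degree. Therefore $I_1=\Gal(K)$, where $K$ belongs to a finite set of extensions of $W[1/\ell]$ that depends only on $\ell$ and $g$. By the Hodge--Tate decomposition, the Sen operator of $T$ is an idempotent of trace $g$. We let $\Theta$ be $b$ times this operator and apply Lemma \ref{sen}. \hfill$\Box$

\section{Homothety results}

We keep the notation of Section \ref{localSec} until the end of the proof of Theorem \ref{overQ}. The following lemma uses class field theory to pass from $\Theta$ to the whole Galois group. Put $k=2n+1$.

\begin{lemm}\label{recip}
Let $L\subset2\ell\End(T)$ be a $\Zz_\ell$-submodule with $\exp(L)\subset\Gamma$. Let $\Theta\in\End(T\otimes C)$ satisfy $\tr\Theta=bg$ and $\ell^m\Theta\in L\otimes\OO$, where $m\ge 0$. Let $Q$ be a quotient of $\bigwedge^r(T\otimes\OO)$ on which $\Gamma$ acts through an abelian group and $\ell^m\Theta$ acts as $\ell^ms$, with $s\in\Zz$. Let $Q'$ be the largest quotient of $Q$ on which $\sigma^b$ acts trivially for all $\sigma\in\ker\chi$.
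\begin{enumerate}
\item[(a)] If $x\in\OO$ annihilates $Q'$, then $x^{8^n}$ annihilates $Q$.
\item[(b)] If $\chi(\sigma)\in1+b\ell^{m+k}\Zz_\ell$, then $\sigma^b$ acts on $Q'$ as $\chi(\sigma)^s$.
\end{enumerate}
\end{lemm}

{\em Proof.} Let $\cA$ be the $\Zz_\ell$-span of $\Gamma$ in $\End(\bigwedge^rT)$. It is an algebra of rank at most $4^n$, and its image $\ol{\cA}$ in $\End(Q)$ is commutative. Let $\fn\subset\ol{\cA}$ be the ideal generated by the elements $\sigma^b-1$ with $\sigma\in\ker\chi$. Then $Q'=Q/\fn Q$.

By the Kronecker--Weber theorem it suffices to let $\sigma$ run through the inertia groups at the primes $p\ne\ell$. For such $\sigma$ the element $\rho(\sigma^b)$ is unipotent. By Nakayama's lemma $\fn$ is generated by at most $4^n$ elements whose $2^n$-th powers vanish. Hence $\fn^{8^n}=0$, which gives (a).

Let $X\in L$ and $\gamma=\exp X$. The element $\gamma-1$ is nilpotent in $\cA/\ell\cA$. So $\gamma^{\ell^{2n}}\in1+\ell\cA$ and $\gamma^{\ell^k}\in1+\ell^2\cA$. Thus $L'=\ell^kL$ acts on $\bigwedge^rT$ through $\ell^2\cA$. Moreover $\chi(\exp X)=\exp(\tr X/g)$ for $X\in L'$. For $Z\in\ell^2\cA$, the element $\exp Z-1$ is the product of $Z$ and a unit of $\cA$. Hence $Z$ annihilates $Q'$ if and only if $\exp Z$ acts trivially on $Q'$. In particular $bX$ annihilates $Q'$ for every $X$ in $L'_0=L'\cap\ker(\tr)$.

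The element $\ell^{m+k}\Theta$ of $L'\otimes\OO$ has its trace in $\Zz_\ell$. So it is congruent modulo $L'_0\otimes\OO$ to some $X_1\in L'$ of trace $\ell^{m+k}bg$. It follows that $bX_1-b\ell^{m+k}s$ annihilates $Q'$. Hence, for $y\in\Zz_\ell$, the element $\exp(yX_1)^b$ acts on $Q'$ as $\exp(yb\ell^{m+k})^s$. We have $\chi(\exp(yX_1))=\exp(yb\ell^{m+k})$, and the action of $\sigma^b$ on $Q'$ depends only on $\chi(\sigma)$. This proves (b). \hfill$\Box$

\begin{thm}\label{overQ}
For every $g\ge1$ there are positive integers $c_0$ and $\kappa_0$ with the following property. Let $A/\Qq$ be an abelian variety of dimension $g$ with potentially good reduction at a prime $q$. Then there is a positive integer $\Delta\le q^{\kappa_0}$ such that the following hold for every prime $\ell\ne q$.
\begin{enumerate}
\item[(a)] If $\ell\mid\Delta$, then $\rho_\ell(H_\ell)$ contains $1+\Delta\Zz_\ell$.
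\item[(b)] If $\ell\nmid\Delta$, then $\rho_\ell(H_\ell)$ contains $1+\ell\Zz_\ell$.
\item[(c)] If $\ell\nmid\Delta$, then $\rho_\ell(H'_\ell)$ contains $\mu_{\ell-1}^{c_0}$. If in addition $A$ has potentially good reduction at $\ell$, then $\rho_\ell(H_\ell)$ contains $\mu_{\ell-1}^{c_0}$.
\end{enumerate}
\end{thm}

{\em Proof.} The constants $\kappa_1,\kappa_2,\kappa_3$ below depend only on $g$. Let $a=a(n,b)$ be as in Proposition \ref{universal}, and put $\ell_0=\max(20n^2b,\,a,\,2^n+1)$. Let $t$ be the least common multiple of $b$ and the orders of the groups $(\Zz_\ell/b\ell^{m_\ell+k})^\times$ for $\ell\le\ell_0$. Then $\ell_0$ and $t$ depend only on $g$.

Let $F\in\Gal(\Qq)$ be a Frobenius element at $q$. For $\ell\ne q$ we have $\chi(F)=q$. The characteristic polynomial of $\rho_\ell(F)$ has integer coefficients independent of $\ell\neq q$, and its complex roots have absolute value $q^{1/2}$ (cf.\ \cite[Thm.\ 3]{ST}). Put
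$$D=\prod_{(r,s)\ \mathrm{unbalanced}}\Big|\det\Big(F^{tb}-q^{ts}\ \Big|\ {\textstyle\bigwedge^r}T\Big)\Big|.$$
This is an integer independent of $\ell\ne q$, and $D\le q^{\kappa_1}$. It is non-zero, because the eigenvalues of $F^{tb}$ on $\bigwedge^rT$ have absolute value $q^{tbr/2}\neq q^{ts}$. We use below that $(L\otimes\OO)\cap\End(T)=L$ for every submodule $L$ of $\End(T)$.

{\em The primes $\ell\le\ell_0$.} Take $L$ and $\Theta$ from Proposition \ref{small}, and put $z=\ell^{m_\ell}$. Let $Q=Q_{r,s}(z\Theta,z,\Gamma)$ with $(r,s)$ unbalanced. By Lemma \ref{recip}(b), applied to $\sigma=F^t$, the operator $F^{tb}-q^{ts}$ annihilates $Q'$. So $D$ annihilates $Q'$, and $D^{8^n}$ annihilates $Q$. We have $M(z\Theta,\Gamma)\subset L\otimes\OO$. Proposition \ref{universal} therefore gives $a(zD^{8^n})^a\Id\in L$. Taking exponentials, we obtain
\begin{equation}\label{smallbound}
1+\ell^{\kappa_2(1+v(D))}\Zz_\ell\subset\rho(H_\ell).
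\end{equation}

{\em The primes $\ell>\ell_0$.} Take $L$, $\Theta$ and $\sigma_0$ from Proposition \ref{large}. Let $Q=Q_{r,s}(\Theta,1,\Gamma)$ with $(r,s)$ unbalanced. The inertia group at $\ell$ of the maximal abelian extension of $\Qq$ is $\Zz_\ell^\times$. Hence $\sigma_0^{\ell-1}$ acts trivially on $Q$, and $Q$ is the sum of the eigenspaces $Q_\zeta$ of $\sigma_0$ with $\zeta\in\mu_{\ell-1}$. Suppose that $Q_\zeta\neq0$. Then the integer attached to $\zeta$ in Proposition \ref{large}(c) is congruent to $s$ modulo $\ell$, and so it equals $s$. Thus $\sigma_0^b$ acts on $Q$ as $\chi(\sigma_0)^s$.

Together with Lemma \ref{recip}(b) for $m=1$, this shows that $\sigma^b$ acts on $Q'$ as $\chi(\sigma)^s$ whenever $\chi(\sigma)\in\mu_{\ell-1}^b(1+\ell^{k+1}\Zz_\ell)$. Let $f$ be the operator $q^{-ts}F^{tb}$ on $\bigwedge^rT$. Taking $\sigma=F^{t\ell^k}$, we see that $\det(f^{\ell^k}-1)$ annihilates $Q'$.

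An eigenvalue $\alpha$ of $f$ has degree at most $2^n<\ell-1$ over $\Qq_\ell$. So $v(\alpha^{\ell^k}-1)$ is zero if $v(\alpha-1)=0$, and it equals $v(\alpha-1)+k$ otherwise. Hence
$$v(\det(f^{\ell^k}-1))\le(1+2^nk)\,v(D).$$
By Proposition \ref{large}(b) we have $M(\Theta,\Gamma)\subset\ell^{-1}L\otimes\OO$. We apply Lemma \ref{recip}(a) and Proposition \ref{universal}, noting that $\ell\nmid a$. This gives
\begin{equation}\label{largebound}
1+\ell^{1+\kappa_3v(D)}\Zz_\ell\subset\rho(H_\ell).
\end{equation}

Let $\Delta$ be the product of the powers of $\ell$ that occur in (\ref{smallbound}) and (\ref{largebound}), taken over the primes $\ell\neq q$ with $\ell\le\ell_0$ or $\ell\mid D$. Then $\Delta\le q^{\kappa_0}$ for some $\kappa_0$ depending only on $g$, and (a) and (b) hold.

{\em The homotheties of finite order.} Let $\ell\nmid q\Delta$, so that $\ell>\ell_0$ and $\ell\nmid D$. Write $\ol\chi$ for the reduction of $\chi$ modulo $\ell$.

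{\bf Claim:} {\em The determinant $\psi_S$ of a subquotient $S$ of the $\Gal(\Qq)$-module $T\otimes\ol{\Ff}_\ell$ satisfies $\psi_S^{b^2}=\ol\chi^{\,rb^2/2}$, where $r=\dim S$.}

Both sides are multiplicative in exact sequences, so we may assume that $S$ is a non-zero quotient. The character $\psi_S^b$ is unramified at all primes other than $\ell$ and has order prime to $\ell$. Hence it is a power of $\ol\chi$. As above, $\psi_S(\sigma_0)$ is the reduction of an eigenvalue $\zeta\in\mu_{\ell-1}$ of $\sigma_0$ on $\bigwedge^r(T\otimes W)$. Proposition \ref{large}(c) gives $\psi_S(\sigma_0)^b=\ol\chi(\sigma_0)^s$ with $0\le s\le rb$, and therefore $\psi_S^{b^2}=\ol\chi^{\,bs}$. Evaluating at $F^{t/b}$ shows that $\ell$ divides $\det(F^{tb}-q^{ts}\,|\bigwedge^rT)$. Since $\ell\nmid D$, we have $2s=rb$. This proves the claim.

Let $H$ be a closed normal subgroup of $\Gal(\Qq)$ and $\sigma\in H$. We apply Lemma \ref{finite} to the action of $\Gal(\Qq)$ on the semisimplification of $T\otimes\ol{\Ff}_\ell$. It gives $\tau\in H$ that acts on each composition factor $S$ by a scalar $y_S$ with $y_S^{\dim S}=\psi_S(\sigma)^{J(n)}$. By the claim,
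$$y_S^{\,n!\,b^2}=\ol\chi(\sigma)^{c_1}\quad\mbox{for all $S$},\qquad\mbox{where } c_1=n!\,b^2J(n)/2.$$
Hence the powers $\rho(\tau)^{n!\,b^2\ell^j}$ converge, as $j\to\infty$, to the Teichm\"uller lift of $\ol\chi(\sigma)^{c_1}$. This homothety therefore lies in $\rho(H)$.

If $A$ has potentially good reduction at $\ell$, then it has good reduction at the places of $K_0$ above $\ell$, and we can take $H=H_\ell$ and $\sigma=\sigma_0$. In general, let $\sigma$ be the component of $\sigma_0$ at the primes less than $\ell$, in the procyclic group generated by $\sigma_0$. Then $\chi(\sigma)=\chi(\sigma_0)$. Moreover $\sigma\in H'_\ell$, since $\sigma_0$ acts on $T_p(A)$ through a pro-$p$ group for $p\ne\ell$. So we can take $H=H'_\ell$. In both cases the group generated by $\chi(\sigma)$ contains $\mu_{\ell-1}^b$. Thus (c) holds with $c_0=bc_1$. \hfill$\Box$

From now on $A$ is an abelian variety of dimension $g$ over a number field $K$ of degree $d$.

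\begin{coro}\label{maincoro}
There is a positive integer $c\le q(A)^{\kappa}$, with $\kappa$ depending only on $g$ and $d$, such that $\rho_\ell(H'_\ell)$ contains $(\Zz_\ell^\times)^c$ for every prime $\ell$, and the adelic image of $\Gal(K)$ contains $x^c$ for every $x\in\widehat{\Zz}^\times$ with $x\equiv1\bmod N(A)$.
\end{coro}

{\em Proof.} Suppose first that $K=\Qq$. Apply Theorem \ref{overQ} to the two smallest primes not dividing $N(A)$. Let $\Delta_1$ and $\Delta_2$ be the resulting integers, and put $c=c_0\phi(\Delta_1)\phi(\Delta_2)$. Every $\ell$ differs from one of the two primes. Hence $\rho_\ell(H'_\ell)\supset(\Zz_\ell^\times)^c$ and $\rho_\ell(H_\ell)\supset(\Zz_\ell^\times\cap(1+\ell\Zz_\ell))^c$ for all $\ell$, and $\rho_\ell(H_\ell)\supset(\Zz_\ell^\times)^c$ for $\ell\nmid N(A)$. The adelic image is closed, so it contains $\prod_\ell\rho_\ell(H_\ell)$. This settles the case $K=\Qq$.

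In general let $A'$ be the Weil restriction of $A$ to $\Qq$. Over $\ol{\Qq}$ it is the product of the conjugates of $A$. So $\dim A'=gd$ and $N(A')=N(A)$. Moreover $A$ is a quotient of $A'_K$. If $\tau\in\Gal(\Qq)$ acts on $T_p(A')$ as a scalar $x$, then $\tau^{d!}$ lies in $\Gal(K)$ and acts on $T_p(A)$ as $x^{d!}$. It therefore suffices to multiply the integer $c$ of $A'$ by $d!$. \hfill$\Box$

\begin{coro}\label{heightcoro}
There is a constant $\kappa'$, depending only on $g$ and $d$, such that the integer $c$ of Corollary \ref{maincoro} satisfies $c\le(\log16N(A))^{\kappa'}$ and $c\le\max(2,h_F(A))^{\kappa'}$. Here $h_F(A)$ is the stable Faltings height.
\end{coro}

{\em Proof.} All but two of the primes up to $q(A)$ divide $N(A)$. By Chebyshev's estimate, $q(A)$ is at most an absolute constant times $\log16N(A)$. This gives the first bound.

For an abelian variety of dimension $g$ over a number field $K'$, let $N^0$ be the product of the norms of the primes of bad reduction. By \cite[Thm.\ 1.1]{Pa}, its Faltings height over $K'$ is at least $\epsilon_1\log(N^0)/[K':\Qq]-\epsilon_2$, where $\epsilon_1>0$ and $\epsilon_2$ depend only on $g$. We apply this over $K'=K(A[12])$, where $A$ is semistable. It follows that $\log N(A)$ is at most $\max(1,h_F(A))$ times a constant depending only on $g$ and $d$. \hfill$\Box$

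\begin{coro}\label{applcoro}
Let $c$ be as in Corollary \ref{maincoro}.
\begin{enumerate}
\item[(a)] If $P\in A(\ol K)$ has finite order $m$, and $m$ has $\omega$ distinct prime factors, then $[K(P):K]\ge\phi(m)/(2c)^{\omega}$. In particular, for every $\varepsilon>0$ we have $[K(P):K]\ge\eta\, m^{1-\varepsilon}$, where $\eta>0$ depends only on $g$, $d$, $q(A)$ and $\varepsilon$.
\item[(b)] Let $\ell>c+1$ be a prime and $j\ge1$. Then $H^1(\Gal(K(A[\ell^j])/K),A[\ell^j])=0$. A point of $A(K)$ that is divisible by $\ell^j$ over almost all completions of $K$ is divisible by $\ell^j$ in $A(K)$.
\end{enumerate}
\end{coro}

{\em Proof.} Write $P=\sum_\ell P_\ell$ with $P_\ell$ of order $\ell^{j_\ell}$, and adjoin the points $P_\ell$ to $K$ in decreasing order of $\ell$. The group $H'_\ell$ fixes the points adjoined before $P_\ell$. The orbit of $P_\ell$ under $H'_\ell$ has at least $\phi(\ell^{j_\ell})/2c$ elements. Multiplying the degrees gives (a).

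If $\ell>c+1$, then the Galois group in (b) contains a homothety $x\not\equiv1\bmod\ell$. This element is central, so the unit $x-1$ annihilates the cohomology. The local-global principle follows from this vanishing by \cite[Prop.\ 2.1]{DZ}. \hfill$\Box$

\begin{rema}\label{limits}
{\em If $A(K)$ has a point of order $\ell^j$, then $\phi(\ell^j)\le2c(A)$. So a bound for $c(A)$ in terms of $g$ and $d$ alone, valid for all $A$, would imply the uniform boundedness conjecture for torsion points. For the adelic image, Corollary \ref{maincoro} shows that it contains $(\widehat{\Zz}^\times)^{c\,\phi(N(A))}$. We do not know whether the factor $\phi(N(A))$ can be removed.}
\end{rema}

\end{document}
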